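\documentclass{article}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\usepackage{amssymb,amsmath,amsthm}

\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\mathrm e}
\def\KK{\mathcal K}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Singular continuous spectrum and absence of decay for $N$-body Schr\"odinger operators on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the absence of singular continuous spectrum for $N$-body Schr\"odinger operators does not carry over from $\R^d$ to $\Z^d$. For each $d\ge3$ we construct a translation-invariant Hamiltonian of $24$ spinless particles, with nearest-neighbour kinetic energy and finitely supported pair potentials with hard cores, whose singular continuous spectrum contains an interval. Some of its continuous states do not decay at all, and no conjugate operator satisfies a Mourre estimate at their energies. The same holds at every fixed total momentum. We also obtain a fixed $N$-body Hamiltonian for which the spectral type of a finitely supported state is undecidable, and gapped spin systems with singular continuous spectrum in every dimension.
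\end{abstract}

\tableofcontents

\section{Introduction and main results}

Commutator methods turn information on $[iH,A]$, for a Hamiltonian $H$ and an auxiliary self-adjoint operator $A$, into decay in time. Richard and Tiedra de Aldecoa \cite{RT} give a very general version of this principle. If the operators $D_t:=\frac1t[A,\e^{-itH}]\e^{itH}$ have a strong limit $D$, then
\begin{equation}\label{eq_decay}
\lim_{t\to\infty}\langle\varphi,\e^{-itH}\psi\rangle=0\quad\hbox{for all $\varphi\in\ker(D)^\perp$ and all $\psi$,}
\end{equation}
with polynomial rates under further assumptions. The space $\ker(D)^\perp$ lies in the continuous subspace of $H$, and in many of their examples, continuous or discrete, it is all of it. It is natural to ask whether a suitable $A$ can always be found when finitely many particles interact over a finite range.

In $\R^d$ the generator of dilations gives a Mourre estimate away from thresholds, and $N$-body Schr\"odinger operators have no singular continuous spectrum. This is the theorem of Mourre \cite{Mou} and Perry, Sigal and Simon \cite{PSS}; see \cite{ABG}, and \cite{BGS,Gri} for hard-core interactions. On $\Z^d$, Mourre theory covers periodic one-body operators \cite{GN} and two-body problems \cite{GS}. For more particles, the centre of mass of a cluster does not separate, and the work on non-quadratic kinetic energies \cite{Der,Ger} needs additional hypotheses. To our knowledge, it has remained open whether singular continuous spectrum can occur. It is known to occur for periodic operators with hopping of infinite range \cite{KPST}.

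We show in this paper that it does occur, and that even \eqref{eq_decay} can fail on the continuous subspace. Let $\tau_1,\dots,\tau_N>0$, let $V_{ij}:\Z^d\to\R\cup\{+\infty\}$ be finitely supported, and set
$$
\Omega:=\big\{X\in(\Z^d)^N\mid V_{ij}(X_i-X_j)<\infty\hbox{ for all }i<j\big\}.
$$
By an \emph{$N$-body Hamiltonian} we mean the bounded self-adjoint operator in $\ell^2(\Omega)$
\begin{equation}\label{eq_H}
(H\psi)(X):=\sum_{i=1}^N\tau_i\sum_{|e|=1}\psi(X_1,\dots,X_i+e,\dots,X_N)+\sum_{i<j}V_{ij}(X_i-X_j)\psi(X),
\end{equation}
where $\psi=0$ outside $\Omega$. Up to an additive constant and a change of sign of $\psi$ on the odd sublattice, $H$ is the Schr\"odinger operator $-\sum_i\tau_i\Delta_i+\sum_{i<j}V_{ij}$.

Our main result (Theorem \ref{thm_main}) gives, for each $d\ge3$, a $24$-body Hamiltonian with
$$
\sigma_{\rm sc}(H)\supset[-2,2],
$$
and an infinite-dimensional space of continuous states $\psi$ for which $\e^{-it_kH}\psi\to\psi$ along a sequence $t_k\to\infty$. Both properties persist at each fixed total momentum. Whatever the choice of $A$, the operator $D$ vanishes on these states, and no Mourre estimate holds at their energies (Proposition \ref{prop_Mourre}).

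The construction occupies Section \ref{sec_embed}. It exploits the fact that on a lattice, unlike in $\R^d$, interference can make a bound cluster stand exactly still. In Section \ref{sec_mol} we bind four particles into a molecule which can either travel along a line or rest in a dark state. In Section \ref{sec_mirror} we find pair potentials which stop one molecule and start another, without reflection at any energy. In Section \ref{sec_machine} we let the molecules run a reversible counter machine. The history of the computation spans a reducing subspace on which $H$ is a Jacobi matrix, whose coefficients are chosen by the machine (Theorem \ref{thm_embed}).

Section \ref{sec_app} contains the applications. Besides the results above, they include the undecidability of the spectral type of finitely supported states for one fixed Hamiltonian, and singular continuous spectrum for gapped spin systems in all dimensions. The facts on Jacobi matrices that we need are proved in Appendix \ref{sec_Jacobi}.

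Several ideas are borrowed. Encoding a computation as a path on which a Hamiltonian hops is due to Feynman \cite{Fey}. Computing by collisions goes back to \cite{FT}, and computing with interacting quantum particles on graphs appears in \cite{CGW}, where the graph and the number of particles depend on the computation. Undecidability results for classical motion and for spin chains are in \cite{Moo,BCLP}. States localised by interference, and their release by interactions, are known from \cite{Sut,VDMB}. Sparse perturbations and barriers as a source of singular spectrum come from \cite{Pea,SSp,SSt}. Our contribution is the exact realisation of this mechanism by finitely many structureless particles with pair potentials.

The construction uses hard cores and two different masses. We do not settle the case of everywhere finite potentials in \eqref{eq_H}, the case of identical particles, or nearest-neighbour hopping in dimensions $d\le2$.

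\bigskip\noindent
{\bf Notations:} $\N:=\{0,1,2,\dots\}$. We regard $\Z^3$ as a sublattice of $\Z^d$, with coordinates $(x,y,z)$ and unit vectors $e_x,e_y,e_z$. A \emph{step} is the displacement of one particle by a unit vector. We write $E^H(\cdot)$ for the spectral projections of $H$ and $P_{\rm c}(H)$ for the projection onto its continuous subspace.

\section{Jacobi matrices inside $N$-body Hamiltonians}\label{sec_embed}

Throughout this section, $d\ge3$.

\subsection{Molecules}\label{sec_mol}

A molecule consists of a \emph{frame} of three particles $a,b,c$ with $\tau=1$ and a \emph{runner} $r$ with $\tau=1/\sqrt2$. We use the same letters for their positions. We first prescribe a periodic motion, and then show that hard cores enforce it. The motion depends on a nonempty finite set $B\subset\{100,200,\dots\}$ and an even integer $Y\ge2\max B+100$. Set $h:=2Y+2$.

The frame performs \emph{strokes} numbered by $t\in\Z$. Stroke $t$ is made by $a,b,c$ for $t\equiv1,2,0\pmod3$ respectively. It consists of steps in a direction $u_t$ given by
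$$
\begin{array}{c|cccc}
t\bmod4&1&2&3&0\\\hline
u_t&e_x&e_z&-e_x&-e_z\\
\hbox{number of steps}&60&h&40&h
\end{array}
$$
All four particles are at the origin before stroke $1$. Twelve strokes translate the frame by the \emph{period} $20e_x$.

The runner moves by \emph{jumps}. A jump crosses a unit square of the plane $z=0$ diagonally, in two steps, through either of the two other vertices. We call these two vertices the \emph{corners} of the jump. During stroke $4$ the runner makes $Y$ jumps $(\pm1,1,0)$, and during stroke $10$ it makes $Y$ jumps $(\pm1,-1,0)$. In both strokes the $n$-th jump takes place after $2n$ steps of $a$, while the frame waits. The signs are the following.
\begin{itemize}
\item In stroke $4$ they are $-,+,-,+,\dots,-,+$, except that for each $y_0\in B$ the twenty signs starting at $(0,y_0,0)$ are replaced by ten $+$ followed by ten $-$. We call this excursion the \emph{bump} at $y_0$.
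\item In stroke $10$ they are twenty $+$ followed by $+,-,\dots,+,-$.
\end{itemize}
The runner also advances by $20e_x$, and we repeat its motion periodically.

Let $\Lambda\subset(\Z^d)^4$ be the set of configurations that occur, both corners of each jump included. For each of the six pairs $f,g$ of particles, let $\Gamma_{fg}$ be the finite set of values of $f-g$ on $\Lambda$. We put $V_{fg}:=+\infty$ at the points outside $\Gamma_{fg}$ having a neighbour in $\Gamma_{fg}$, and $V_{fg}:=0$ elsewhere. A step from $\Lambda$ is then allowed exactly when all six differences stay in their sets $\Gamma_{fg}$.

\begin{Lemma}[Rigidity]\label{lemma_mol}
\begin{enumerate}
\item[(a)] Two stages of the motion give configurations differing by a translation only if they are a whole number of periods apart.
\item[(b)] The allowed steps from $\Lambda$ are exactly the steps of the motion and their reverses.
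\end{enumerate}
\end{Lemma}

\begin{proof}
Strokes $t-1$ and $t+1$ are made by different particles in opposite directions. So they move the difference of these two particles along one straight segment. Hence, in one period, each of $a-b$, $b-c$, $c-a$ goes once around the boundary of a $100\times2h$ rectangle, each side consisting of two strokes.

(a) Each step of the frame advances two of these differences. If both come back to their initial values, all the steps of a period have been made. So the shape of the frame determines its stage modulo the period, and then $r-a$ determines the stage of the runner.

(b) Steps out of $\Z^3$ are clearly forbidden. We consider the frame first. During stroke $t$, the difference of the two idle particles is inside a side orthogonal to $u_t$. Strictly inside the stroke, the other two differences are inside sides parallel to $u_t$. Thus the idle particles cannot step, and the third can only step by $\pm u_t$. Now consider the instant between stroke $t$, made by $f$, and stroke $t+1$, made by $g$, and let $k$ be the third particle. Then $f-k$ is inside a side parallel to $u_t$, $g-k$ is inside a side parallel to $u_{t+1}$, and $f-g$ is at a vertex of its rectangle. This leaves only the step $-u_t$ of $f$ and the step $u_{t+1}$ of $g$. So the frame can only follow its motion, forwards or backwards.

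Next, suppose that $a$ is strictly inside stroke $4$ or $10$. The horizontal slice of $\Gamma_{ra}$ at the corresponding height has two pieces, one from each of these strokes. They are at distance at least $18$, because the runner has $x\in[-1,21]$ and $a$ moves by $-40e_x$ in between. The current piece is a single point after an odd number of steps of $a$, and is the square of the current jump after an even number. Therefore the horizontal steps of the runner are exactly the prescribed ones. Moreover, at the height of a jump, $a$ can advance only if the jump is finished and can retreat only if it has not begun. This settles the steps of the frame.

It remains to treat the other steps of the runner. If it has $0<y<Y$, only vertical steps are left. Points of $\Gamma_{rb}$ with $0<y<Y$ occur at just two heights, which differ by $h$, so these steps are forbidden.

Let $y\in\{0,Y\}$. If $a$ is not strictly inside stroke $4$ or $10$, the steps $\pm e_y$ are forbidden, since at that height $\Gamma_{ra}$ only has points with $y\in\{0,Y\}$. For the steps $\pm e_x,\pm e_z$, let $r_*$ be the position at which the runner waits on this level, from stroke $s$ to stroke $s+6$, where $s\in\{4,10\}$. By the choice of the first and last signs, its only other positions on this level are the corners $r_*-u_{s+1}$ in stroke $s$ and $r_*-u_{s+7}$ in stroke $s+6$. Let $U_a,U_b,U_c$ be the paths traced in the strokes
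$$
(s,s+3,s+6),\qquad(s+1,s+4,s+7),\qquad(s-1,s+2,s+5).
$$
They are U-shaped, so only consecutive points on them are neighbours. For $f=b,c$, the point $f+u_{t+1}$ lies on $U_f$ during strokes $t=s$ and $t=s+6$. Hence the part of $\Gamma_{rf}$ on our level is contained in $r_*-U_f$. The same holds for $f=a$, apart from two pendant points coming from the two corners. Within the level, these only allow the prescribed steps between $r_*$ and the corners.

Any other allowed step $e$ of the runner must therefore satisfy $-e\in\Delta_a\cap\Delta_b\cap\Delta_c$, where $\Delta_f$ consists of the next step of $f$ and the reverse of its previous step. During stroke $t$, these sets are $\{-u_t,u_{t+1}\}$ and $\{u_t,u_{t+1}\}$ for the two idle particles, and a subset of $\{u_t,-u_t,-u_{t+1}\}$ for the third. Their intersection is empty.
\end{proof}

Thus $\Lambda$ is a doubly infinite chain in which some vertices are doubled, namely those where the runner is at a corner. To a doubled vertex $X^\pm$ we associate the \emph{bright} and \emph{dark} vectors
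$$
\tfrac1{\sqrt2}(\delta_{X^+}+\delta_{X^-})\quad\hbox{and}\quad\tfrac1{\sqrt2}(\delta_{X^+}-\delta_{X^-}).
$$
Let $(\phi_n)_{n\in\Z}$ list, in their order along the chain, the bright vectors and the vectors $\delta_X$ of the simple vertices. Since the runner has $\tau=1/\sqrt2$, the Hamiltonian $H_\Lambda$ of the molecule satisfies
\begin{equation}\label{eq_mol}
H_\Lambda\phi_n=\phi_{n-1}+\phi_{n+1},\qquad H_\Lambda\chi=0\quad\hbox{for each dark vector $\chi$.}
\end{equation}

\subsection{Mirrors}\label{sec_mirror}

We now describe a billiard in $\R^m$ and realise it with $m$ molecules. For $i=1,\dots,m$, let $S_i\subset\R$ be a nonempty discrete set with $S_i+1=S_i$. Its points are the \emph{stations} of molecule $i$.

A \emph{mirror} consists of two molecules $i\ne j$, stations $\alpha\in S_i$ and $\beta\in S_j$, an \emph{open side} (left or right) of each of these stations, and a \emph{weight} $v\ge0$. Its \emph{locus} is
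$$
\big\{\xi\in\R^m\mid(\xi_i,\xi_j)=(\alpha+n,\beta+n)\hbox{ for some }n\in\Z\big\}.
$$
We consider finite families of mirrors with distinct loci.

A \emph{run} is a finite or one-sided infinite polygonal line with vertices in $\prod_iS_i$, whose segments, called \emph{moves}, change one coordinate each. Consecutive moves must change different coordinates. The run is \emph{legal} if:
\begin{enumerate}
\item[(R1)] it meets the loci only at its vertices, and each vertex lies in exactly one locus;
\item[(R2)] each move incident to a vertex is made by one of the two molecules of the mirror there, and lies on the open side of its station;
\item[(R3)] the weight of this mirror is $0$ at the endpoints of the run and positive at the other vertices.
\end{enumerate}

\begin{Proposition}[Realisation of mirrors]\label{prop_mirror}
For each finite family of mirrors there exist a $4m$-body Hamiltonian $H$ and a constant $C$ with the following property. Each legal run gives a sequence $(\psi_n)_{n\ge0}$ of finitely supported vectors, which is finite if and only if the run is finite, such that:
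\begin{enumerate}
\item[(a)] One has
\begin{equation}\label{eq_Jacobi}
H\psi_n=a_{n-1}\psi_{n-1}+a_n\psi_{n+1},
\end{equation}
where terms beyond the ends are omitted. Along the run, a move of length $\ell$ contributes to $(a_n)$ between $1$ and $C(1+\ell)$ coefficients equal to $1$, and each interior vertex contributes the weight of its mirror.
\item[(b)] The vectors $\psi_n$ and all their $\Z^d$-translates form an orthonormal family.
\end{enumerate}
The potentials take only the values $0$, $+\infty$ and $\pm v$, with $v$ a weight.
\end{Proposition}

\begin{proof}
To each class $\alpha\in S_i/\Z$ assign a number $y_\alpha=100\cdot2^n$. Use a different $n\in\N$ for each class of each molecule, increasing with the representative of $\alpha$ in $[0,1)$. Give molecule $i$ bumps at its numbers $y_\alpha$, and take the same large $Y$ for all molecules. We identify the station $\alpha$ with the jump from $o_\alpha+(6,6)$ to $o_\alpha+(7,7)$, where $o_\alpha:=(20\lfloor\alpha\rfloor,y_\alpha)$ and the coordinate $z=0$ is omitted. This identification preserves the order. The corners of this jump are $o_\alpha+(7,6)$ and $o_\alpha+(6,7)$, which we label $+$ and $-$.

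For a mirror with data $i,\alpha,j,\beta,v$, we define potentials between the two molecules.
\begin{itemize}
\item The potential between the runners is $v$ if $r_i-r_j=o_\alpha-o_\beta$, and $-v$ if $r_i-r_j=o_\alpha-o_\beta\pm(1,-1)$.
\item Consider the runner of $i$ at the end of the jump $\alpha$ on the side which is not open, and the particle $a$ of $j$ at its position during the jump $\beta$. We forbid this value of their difference, and do the same with $i$ and $j$ exchanged.
\end{itemize}
All other values are $0$. We claim that, if molecule $i$ or $j$ is at a corner of some station, these potentials act only in the intended situations, up to a common translation by periods.

For the first potential, suppose that $r_j$ is at a corner of a station $\beta'$; the other case is symmetric. If $r_i-r_j$ has one of the three values, then
$$
r_i=o_\alpha-o_\beta+o_{\beta'}+w,\qquad w\in\{(5,8),(6,7),(7,6),(8,5)\}.
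$$
This point has $x\in[5,8]$ modulo $20$ and $y<Y-20$, so it lies on a bump of molecule $i$, say at $y_{\alpha'}$. Then $y_{\alpha'}+y_\beta=y_\alpha+y_{\beta'}$. By uniqueness of binary expansions, $\alpha'\equiv\alpha$ and $\beta'\equiv\beta$ modulo $1$. Since $(5,8)$ and $(8,5)$ are not points of a bump, $r_i$ is at a corner of the matching translate of $\alpha$. In particular, different mirrors use different values of $r_i-r_j$.

For the hard core, the $z$-component of the forbidden difference places the particle $a$ of molecule $j$ at a given height strictly inside stroke $4$ or $10$. Its $x$-coordinate is then a multiple of $20$, and its $y$-coordinate is $0$. So $r_i$ is at the specified end of a translate of the jump $\alpha$, and in particular not at a corner of a station. Molecule $j$ must thus be at a corner of a station, and the height identifies this station as the matching translate of $\beta$. This proves the claim.

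Consider the product vectors in which one molecule, the \emph{active} one, is in a state $\phi_n$ and each other one is in the dark state of a station. They form an orthonormal family. To each move, associate the list of such vectors in which the moving molecule is active and passes from its initial station to its final one, both included. Let $(\psi_n)$ be the concatenation of these lists.

Each $\psi_n$ is supported in $\Omega$. Indeed, by the claim, a hard core could only be met if the active molecule were just on the closed side of a station of a mirror, with its partner at the matching station. The move would then meet this locus, against (R1) or (R2).

By Lemma \ref{lemma_mol} and \eqref{eq_mol}, the kinetic energy acts on $\psi_n$ only through the active molecule. Inside a move the potential vanishes by (R1), and $H\psi_n=\psi_{n-1}+\psi_{n+1}$. At an end of a move, the hard core removes the neighbour on the closed side. The potential is $v$ times the product of the labels of the two corners. So it exchanges ${\rm bright}\otimes{\rm dark}$ and ${\rm dark}\otimes{\rm bright}$, with amplitude $v$. With (R3), this proves (a).

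Note that $\psi_{n-1}\ne\psi_{n+1}$. If $\psi_n=\psi_l$ with $n<l$ and $l$ minimal, then \eqref{eq_Jacobi} gives $\psi_{l-1}\in\{\psi_{n-1},\psi_{n+1}\}$. Hence $l=n+2$, which is impossible. So the $\psi_n$ are orthonormal. Suppose now that $\langle T\psi_n,\psi_l\rangle\ne0$ for a translation $T$. By Lemma \ref{lemma_mol}(a), $T$ is a multiple of the period, so $T\psi_n=\psi_l$. As $T$ commutes with $H$, it is an automorphism of the path $(\psi_n)$. Hence $T^2\psi_0=\psi_0$, and $T$ is trivial. This proves (b).
\end{proof}

\subsection{Counter machines}\label{sec_machine}

A \emph{machine} with counters $c=(c_1,\dots,c_k)\in\N^k$ has finitely many states and finitely many instructions $(q,i,\ast,q')$, with source $q$, target $q'$ and $\ast\in\{+,-,{\sf Z},{\sf P}\}$. The instructions $\pm$ change $c_i$ by $\pm1$. The tests $\sf Z$ and $\sf P$ leave $c$ unchanged, and apply only if $c_i=0$, respectively $c_i>0$.

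As in \cite{Mor}, the machine is (deterministic and) \emph{reversible} if two different instructions share their source, or share their target, only when they are the tests $\sf Z$ and $\sf P$ of one counter. We also require the initial state not to be a target, and the halting state, if there is one, not to be a source. A \emph{computation} starts in the initial state with any values of the counters, never decrements a zero counter, and either goes on forever or reaches the halting state. By reversibility, it never repeats a configuration $(q,c)$.

\begin{Theorem}[Embedding]\label{thm_embed}
Take a reversible machine with $k$ counters, and declare each of its states to be fast or slow. Then there exist a $4(k+3)$-body Hamiltonian $H$, with $\tau_i\in\{1,1/\sqrt2\}$ and $V_{ij}$ valued in $\{0,\pm\frac12,\pm1,+\infty\}$, and a constant $C$, with the following property. Each computation gives finitely supported vectors $\psi_n$ satisfying \eqref{eq_Jacobi} with $a_n\in\{\frac12,1\}$, and:
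\begin{enumerate}
\item[(a)] The $\psi_n$ and all their translates are orthonormal. The sequence is finite if and only if the computation halts, and $\psi_0$ is computable from the initial counters.
\item[(b)] The indices split into consecutive intervals, one for each configuration $(q,c)$ of the computation, of length between $1$ and $C(1+|c|)$.
\item[(c)] On the intervals of fast states, $a_n=1$. Within any stretch of intervals of slow states, at least one of any $C$ consecutive $a_n$ equals $\frac12$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We apply Proposition \ref{prop_mirror} with $k+3$ molecules: a \emph{probe} $P$, a \emph{key} $K$ and \emph{walls} $W_0,\dots,W_k$. A wall is \emph{at rest} when its position $w_i$ is an integer. The counters are stored in the gaps between the walls, as $c_i=w_i-w_{i-1}-5$. A station is \emph{new} if it is not congruent modulo $1$ to any other station of its molecule. We build the run from three kinds of parts.

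(i) \emph{Gates.} Each wall has two mirrors with the probe, with the wall at $0$ and $P$ at $-\frac13$ or $\frac13$. The open side is the right one for the wall, and the one facing away from $0$ for $P$. These gates will be the only mirrors involving a wall at rest.

(ii) \emph{Tracks.} A track $\mu$ belongs to one gap $i$ and has a new station $\kappa_\mu$ of $K$. The only other stations of $K$ will be $\kappa_\mu\pm\delta$, with $\delta>0$ so small that the intervals $[\kappa_\mu-\delta,\kappa_\mu+\delta]$ are disjoint modulo $1$.

A \emph{long} track also has a new station $\pi_\mu\in(\frac13,\frac23)$ of $P$. It consists of the alternating moves
$$
P:\pi_\mu+n\to\pi_\mu+n+1,\qquad K:\kappa_\mu+n\to\kappa_\mu+n+1,
$$
with mirrors at $(\pi_\mu,\kappa_\mu)$ and $(\pi_\mu+1,\kappa_\mu)$. Here and below, the open sides are those on which the indicated moves lie. The track is cut off where $P$ meets the gates at $w_{i-1}+\frac13$ and $w_i-\frac13$. These are its \emph{left and right ends}.

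A \emph{short} track is a single move of $P$ to the right from its left end $w_{i-1}+\frac13$, with $K$ at $\kappa_\mu+w_{i-1}$. If $c_i=0$, the move stops at the gate $w_i-\frac13$, which is its right end. Two short tracks $\mu,\nu$ of one gap may be joined by a \emph{link}: a new station $\gamma\in(5-\frac13,5+\frac13)$ of $P$, with mirrors at $(\gamma,\kappa_\mu)$ and $(\gamma,\kappa_\nu)$. If $c_i>0$, the probe reaches $\gamma+w_{i-1}$ before any gate, the key moves from $\kappa_\mu+w_{i-1}$ to $\kappa_\nu+w_{i-1}$, and the probe returns along $\nu$. Each short track has at most one link.

Tracks can be travelled in either direction. At each end of a track, the position of $K$ relative to the wall at that end is a constant.

(iii) \emph{Junctions.} A junction joins two different ends at the same wall $W$, and shifts $W$ by some $\varepsilon\in\{-1,0,1\}$. Each end belongs to at most one junction. Let the positions of $(W,P,K)$ be $(0,g,\kappa)$ at the first end and $(\varepsilon,g',\kappa')$ at the second. Put $\lambda:=\kappa-\delta$ if the first end is a left end and $\lambda:=\kappa+\delta$ otherwise, and define $\lambda'$ from $\kappa'$ in the same way. Choose a new station $\gamma\in(-\frac13,\frac13)$ of $P$, and new stations $\omega\in(0,1)$, $\omega'\in(\varepsilon,\varepsilon+1)$ and $\omega_*$ of $W$, with $\omega_*$ strictly between $\omega$ and $\omega'$. The junction consists of the following moves and mirrors:
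$$
\begin{array}{c|l|l}
&\hbox{move}&\hbox{mirror at its end}\\\hline
1&W:0\to\omega&(\omega,\kappa)\\
2&K:\kappa\to\lambda&(\lambda,g)\\
3&P:g\to\gamma&(\gamma,\omega)\\
4&W:\omega\to\omega_*&(\omega_*,\lambda)\\
5&K:\lambda\to\lambda'&(\lambda',\omega_*)\\
6&W:\omega_*\to\omega'&(\omega',\gamma)\\
7&P:\gamma\to g'&(g',\lambda')\\
8&K:\lambda'\to\kappa'&(\kappa',\omega')\\
9&W:\omega'\to\varepsilon&\hbox{gate}
\end{array}
$$

(iv) \emph{Legality.} We check (R1), assuming that walls at rest are always at least $5$ apart. For each move, we must list the mirrors between the moving molecule and the stations occupied by the others.

On tracks and links, the walls contribute only the gates. The station $\kappa_\mu$ has no mirrors with $P$ other than those of (ii), and the stations of $P$ introduced in (ii) have no other mirrors at all. So loci are met only at the ends of the moves.

In a junction, $P$ stays in $(-2,2)$, away from the gates of the other walls. In move $1$, the only mirror of $g$ with $W$ is the gate. The only mirror of $\kappa$ with $W$ is $(\omega,\kappa)$, because a track has just one end at $W$. In move $2$, the key passes no other station; moreover $(\kappa,g)$ and $(\lambda,\omega)$ are not mirrors. In move $3$, the only mirrors of $\lambda$ and $\omega$ with $P$ are at $g$ and $\gamma$. In move $4$, the mirrors of $\gamma$ and $\lambda$ with $W$ are at $\omega$, $\omega_*$ and $\omega'$, and the last one is not reached. In move $5$, the station $\gamma$ has no mirror with $K$, and those of $\omega_*$ are at $\lambda$ and $\lambda'$. Moves $6$ to $9$ are symmetric to moves $4$ to $1$. Thus (R1) holds, and (R2) holds by construction.

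(v) \emph{Wiring.} Each state $q$ receives a junction at $W_0$. It also receives an \emph{outward chain} leaving this junction if $q$ is a source, and an \emph{inward chain} arriving at it if $q$ is a target. A chain is a sequence of tracks of its own in consecutive gaps, joined by junctions. All shifts are $0$ unless stated otherwise. By reversibility, the instructions concerned by a given chain are either tests of a single counter or a single instruction $\pm$.

For tests of $c_i$, the chain has long tracks in the gaps $1,\dots,i-1$ and a short track in the gap $i$. An instruction $(q,i,{\sf Z},q')$ is a junction at $W_i$ between the outward short track of $q$ and the inward short track of $q'$. An instruction $(q,i,{\sf P},q')$ is a link between these tracks. By reversibility, no end is in two junctions and no track has two links.

For $(q,i,\pm,q')$, the two chains have long tracks in all gaps and are joined by a junction at $W_k$. To increment, we shift $W_k,\dots,W_i$ by $+1$ in this order, on the way in. To decrement, we shift $W_i,\dots,W_k$ by $-1$ in this order, on the way out. In both cases no gap falls below $5$.

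The junction of the initial state is attached to an unused track. We give its first mirror the weight $0$ and start the run there. Likewise, the eighth mirror in the junction of the halting state has weight $0$, and the run stops there. The gates have weight $1$. Every other mirror belongs to a state $q$, through its junction at $W_0$, its chains, or an instruction with source $q$. It gets the weight $1$ if $q$ is fast and $\frac12$ if $q$ is slow.

Each computation now gives a legal run. The part belonging to a configuration $(q,c)$ has $O(1+|c|)$ moves, all of bounded length. Among any three consecutive vertices, at least one is not a gate. So (a)--(c) follow from Proposition \ref{prop_mirror}.
\end{proof}

\section{Applications}\label{sec_app}

\subsection{Singular continuous spectrum and absence of decay}

For a total momentum $\theta\in\R^d/2\pi\Z^d$, let $H(\theta)$ be the operator \eqref{eq_H} acting on the functions which satisfy $\psi(X_1+z,\dots,X_N+z)=\e^{i\theta\cdot z}\psi(X)$ for $z\in\Z^d$ and are square summable over $\Omega/\Z^d$.

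\begin{Theorem}[Main result]\label{thm_main}
Let $d\ge3$. There exist a $24$-body Hamiltonian $H$, with $\tau_i\in\{1,1/\sqrt2\}$ and $V_{ij}$ valued in $\{0,\pm\frac12,\pm1,+\infty\}$, and a finitely supported vector whose cyclic subspace $\KK$ has the following properties:
\begin{enumerate}
\item[(a)] $H|_\KK$ has purely singular continuous spectrum, equal to $[-2,2]$.
\item[(b)] There exist $\eta>0$ and $t_k\to\infty$ such that $\e^{-it_kH}\psi\to\psi$ for all $\psi$ in the infinite-dimensional space $\KK_0:=E^H\big((2-\eta,2]\big)\KK$.
\item[(c)] For every $\theta$, the operator $H(\theta)$ has a reducing subspace on which it is unitarily equivalent to $H|_\KK$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We build a reversible machine with three counters. Let $G$ be a reversible block of instructions from a state $g$ to a state $g'$, which leaves $c_i$ unchanged and ends with $c_j>0$. Let ${\rm Loop}_{ij}(G)$ be the block from $p$ to $p'$ obtained by adding the instructions
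$$
(p,j,{\sf Z},u),\quad(u,i,-,g),\quad(g',i,{\sf P},w),\quad(w,j,{\sf P},u),\quad(g',i,{\sf Z},p').
$$
It is reversible. Started with $c_i=n\ge1$ and $c_j=0$, it executes $G$ exactly $n$ times and ends with $c_i=0$. Using fresh states for each copy of a block, set
$$
T_{ij}:={\rm Loop}_{ij}(\hbox{add $2$ to $c_j$}),\qquad E_{ij}:={\rm Loop}_{ij}(\hbox{add $1$ to $c_j$};\,T_{j3};\,T_{3j}),
$$
and let $F$ be $E_{12}$ followed by $E_{21}$. Then $E_{12}$ maps $(n,0,0)$ to $(0,f(n),0)$, with $f(n):=4+\dots+4^n$. So $F$ maps $(n,0,0)$ to $(f(f(n)),0,0)$, and no counter exceeds $f(f(n))$ on the way.

Our machine has an initial state $s$ and the instructions $(s,1,{\sf Z},q)$ and $(q,1,+,q')$. From $q'$, two consecutive copies of $F$ lead to a state $q''$, and $(q'',1,{\sf P},q)$ closes the cycle. The states of the second copy of $F$ are slow, and all other states are fast. Started with zero counters, the machine runs forever. Theorem \ref{thm_embed} gives a $24$-body Hamiltonian $H$ which acts on the cyclic subspace $\KK$ of $\psi_0$ as the Jacobi matrix $J$ with coefficients $a_n$.

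The indices split into stretches $(L_{k-1},L_k]$, alternately fast and slow. Let $n_k$ be the value of $c_1$ after the $k$-th execution of $F$. Up to that point the machine has visited at least $n_k$ and at most $O(n_k^3)$ configurations. Hence $n_k-O(1)\le L_k\le O(n_k^4)$ by Theorem \ref{thm_embed}(b). Since $n_{k+1}\ge4^{4^{n_k}}$, we get $L_{k+1}\ge\exp(L_k^2)$ for large $k$. Lemma \ref{lemma_Jacobi} then gives (a) and (b).

Finally, the translates of the $\psi_n$ are orthonormal. So their Bloch sums with momentum $\theta$ are orthonormal, and they satisfy \eqref{eq_Jacobi} with $H(\theta)$ in place of $H$. This proves (c).
\end{proof}

\subsection{Conjugate operators}

Recall that a bounded operator $H$ is of class $C^1(A)$ if the form $[iH,A]$ on the domain of $A$ extends to a bounded operator \cite{ABG}. The next result uses the identity underlying \cite[Thm.~2.1]{RT} in the opposite direction, to pass from the absence of decay to the absence of positive commutators.

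\begin{Proposition}\label{prop_Mourre}
Let $H,\eta,\KK_0$ be as in Theorem \ref{thm_main}, and let $A$ be any self-adjoint operator with $H\in C^1(A)$.
\begin{enumerate}
\item[(a)] If $D_t$ has a strong limit $D$, then $\KK_0\subset\ker(D)$. In particular, $\ker(D)^\perp$ is strictly smaller than the continuous subspace of $H$.
\item[(b)] Let $I$ be an open interval meeting $(2-\eta,2)$, and let $E:=E^H(I)P_{\rm c}(H)$. There is no inequality $E[iH,A]E\ge cE+Q$ with $c>0$ and $Q$ compact.
\end{enumerate}
The same holds for each $H(\theta)$.
\end{Proposition}

\begin{proof}
We have $D_t=\frac1t\int_0^t\e^{-isH}[iH,A]\e^{isH}\,\mathrm ds$, so the $D_t$ are uniformly bounded. The matrix elements of $D_t\e^{-itH}=\frac1t[A,\e^{-itH}]$ on the domain of $A$ are $O(1/t)$. Hence $D_t\e^{-itH}\to0$ weakly. By Theorem \ref{thm_main}(b), $D_{t_k}\psi\to0$ weakly for each $\psi\in\KK_0$. This proves (a).

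For (b), take a unit vector $\psi\in E^H(I)\KK_0$. The inequality and the RAGE theorem would give $\liminf_t\langle\psi,D_t\psi\rangle\ge c$, a contradiction. The last claim follows in the same way from Theorem \ref{thm_main}(c).
\end{proof}

\subsection{Undecidability of the spectral type}

\begin{Proposition}
Let $d\ge3$. There exist $N$, an $N$-body Hamiltonian $H$ and a computable sequence of finitely supported vectors $\psi^{(n)}$ such that:
\begin{enumerate}
\item[(a)] Each $\psi^{(n)}$ is either a finite sum of eigenvectors or absolutely continuous for $H$, and no algorithm decides from $n$ which case occurs.
\item[(b)] The eigenvalues of $H$, and those of each $H(\theta)$, are dense in $[-2,2]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
There is a deterministic counter machine whose set of halting inputs is not recursive \cite{Min}. Every deterministic counter machine is simulated by a reversible one with additional counters \cite{Mor}. If the initial state $q$ of the latter is a target, we redirect the incoming instructions to a new state $q'$. We then add a counter $c_l$, initially zero, a new initial state $s$, and the instructions $(s,l,{\sf Z},q)$, $(q',l,+,q'')$, $(q'',l,{\sf P},q)$.

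Apply Theorem \ref{thm_embed} with all states fast, and let $\psi^{(n)}$ be the vector $\psi_0$ for the input $n$. On its cyclic subspace, $H$ is the adjacency operator of a finite path if the machine halts, and of the half-line $\N$ otherwise. The latter operator is absolutely continuous, which proves (a). The finite paths have unbounded lengths, since otherwise halting would be decidable. A path with $\ell$ vertices has the eigenvalues $2\cos(j\pi/(\ell+1))$, $1\le j\le\ell$. Together with the Bloch sums used above, this proves (b).
\end{proof}

\subsection{Dimensions $1$ and $2$}\label{sec_low}

Take the construction of Theorem \ref{thm_main} for $d=3$. There is a tube $\Z\times[-R,R]^2$ containing the supports of the $V_{ij}$, as well as all positions and differences of positions occurring in the supports of the $\psi_n$ or one step away from them. For an integer $M>2R$, the homomorphisms
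$$
\rho(x,y,z):=(x,y+Mz)\in\Z^2\quad\hbox{and}\quad\rho(x,y,z):=M^2x+My+z\in\Z
$$
are injective on this tube. Transport the potentials by $\rho$, extend them by zero, and let the particles hop by $\pm\rho(e_x),\pm\rho(e_y),\pm\rho(e_z)$. The images of the $\psi_n$ are orthonormal and still satisfy \eqref{eq_Jacobi}. Hence Theorem \ref{thm_main}(a)--(b) holds for $d=1,2$, with a kinetic energy of finite range in place of the nearest-neighbour one.

\subsection{Gapped spin systems}

This example is motivated by the scattering theory of gapped spin systems \cite{BDN}. Let $d\ge1$, and let $H$ be the Hamiltonian of Theorem \ref{thm_main} or of Section \ref{sec_low}. Place $24$ spins $\frac12$ at each site of $\Z^d$, and read them as the occupation numbers of $24$ species. Let $\mathcal N$ be the total number of particles. Let $\mathcal W$ be the sum of the finite parts of the pair potentials and of the hopping terms, where a hop is kept only if the hopping particle violates no hard core before or after it.

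This interaction is bounded, translation invariant and of finite range, and $\pm\mathcal W\le C\mathcal N$. So, for small $\epsilon>0$, the empty product state is a ground state of $\mathcal N+\epsilon\mathcal W$, nondegenerate and with a gap in the representation it generates. The sector with one particle of each species contains $\ell^2(\Omega)$ as a reducing subspace, on which the Hamiltonian is $24+\epsilon H$. Therefore
$$
\sigma_{\rm sc}(\mathcal N+\epsilon\mathcal W)\supset[24-2\epsilon,24+2\epsilon].
$$
Thus, in every dimension, arbitrarily weak translation-invariant perturbations of finite range of a system of independent spins can have singular continuous excitation spectrum.

\appendix

\section{Jacobi matrices with long blocks}\label{sec_Jacobi}

In this appendix we prove the spectral statement used in Theorem \ref{thm_main}. Eigenvalues are excluded by the argument of Simon and Stolz \cite{SSt}. To exclude absolutely continuous spectrum we use two facts from \cite{Rem}. First, every right limit of a bounded half-line Jacobi matrix, with off-diagonal coefficients bounded away from zero, is reflectionless on an essential support of its absolutely continuous spectrum. Second, two whole-line Jacobi matrices which are reflectionless on a common set of positive measure and agree on a half-line are equal.

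\begin{Lemma}\label{lemma_Jacobi}
Let $(Ju)_n:=a_{n-1}u_{n-1}+a_nu_{n+1}$ in $\ell^2(\N)$, with $a_{-1}:=0$ and $a_n\in\{\frac12,1\}$. Let $(L_k)$ be increasing, with $L_{k+1}\ge\exp(L_k^2)$ for large $k$. Assume that $a_n=1$ on $(L_k,L_{k+1}]$ for $k$ even, and that for $k$ odd at least one of any $C$ consecutive $a_n$ in $(L_k,L_{k+1}]$ equals $\frac12$. Then
\begin{enumerate}
\item[(a)] $J$ has purely singular continuous spectrum, equal to $[-2,2]$.
\item[(b)] There exist $\eta\in(0,1)$ and $t_k\to\infty$ such that $\e^{-it_kJ}\to1$ strongly on the range of $E^J\big((2-\eta,2]\big)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We have $\|J\|\le2$, and the long blocks with $a_n=1$ carry Weyl sequences for each $\lambda\in[-2,2]$. So $\sigma(J)=[-2,2]$.

Let $u\ne0$ solve $Ju=\lambda u$ with $|\lambda|\le2$. The one-step transfer matrices have bounded inverses, so $|u_n|^2+|u_{n+1}|^2\ge c\,\e^{-C'n}$ for some $c,C'>0$. On a long block of length $\ell$ with $a_n=1$, the sum of the $|u_n|^2$ is at least $c_\lambda\ell$ times the squared norm of the initial data, with $c_\lambda>0$. For $|\lambda|<2$ this holds because the transfer matrix is elliptic, and for $\lambda=\pm2$ because $(\pm1)^nu_n$ is affine on the block. Thus, for $k$ even,
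$$
\|u\|^2\ge c'(L_{k+1}-L_k)\,\e^{-C'L_k}\to\infty,
$$
and $J$ has no eigenvalues.

Shifting to the first coefficient $\frac12$ in each odd block, we find a right limit with $a_n=1$ for $n<0$ and $a_0=\frac12$. It agrees on a half-line with the free Jacobi matrix, which is reflectionless on $[-2,2]$, but differs from it. By the two facts quoted above, $J$ has no absolutely continuous spectrum.

(b) Let $J'$ be any matrix of the same form in which at least one of any $C$ consecutive coefficients $a'_n$ equals $\frac12$. Then
\begin{align*}
\langle u,(2-J')u\rangle&=\sum_na'_n|u_{n+1}-u_n|^2+\sum_n(2-a'_{n-1}-a'_n)|u_n|^2\\
&\ge\tfrac12\sum_n|u_{n+1}-u_n|^2+\tfrac12\sum_{a'_n=1/2}|u_n|^2\ge\eta\|u\|^2,
\end{align*}
where $\eta\in(0,1)$ depends only on $C$. The last step is the Cauchy--Schwarz inequality on blocks of length $C$.

For $k$ odd, let $J_k$ have the coefficients of $J$ up to $L_{k+1}$ and the coefficients $\frac12$ afterwards. Replacing also its coefficients up to $L_k$ by $\frac12$ is a perturbation of rank at most $L_k+2$, and gives a matrix $J'$ as above. So the spectrum of $J_k$ above $2-\eta$ consists of at most $L_k+2$ eigenvalues. By Dirichlet's theorem on simultaneous approximation, there is a multiple $t_k$ of $k$ with $k\le t_k\le kL_k^{L_k+2}$ such that $|\e^{-it_k\lambda}-1|\le2\pi/L_k$ for all these eigenvalues $\lambda$. Hence, for each continuous function $\varphi$ vanishing on $[-2,2-\eta]$,
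\begin{equation}\label{eq_rec}
(\e^{-it_kJ_k}-1)\varphi(J_k)\delta_0\to0.
\end{equation}

Now $J_k^n\delta_0=J^n\delta_0$ for $n\le L_{k+1}$, and $t_k=o(L_{k+1})$. Expanding the exponential, we get for each polynomial $p$
$$
(\e^{-it_kJ}-1)p(J)\delta_0-(\e^{-it_kJ_k}-1)p(J_k)\delta_0\to0.
$$
By uniform approximation on $[-2,2]$, the same holds with $\varphi$ in place of $p$. So \eqref{eq_rec} holds with $J$ in place of $J_k$. Since $\delta_0$ is cyclic for $J$, the vectors $\varphi(J)\delta_0$ are dense in the range of $E^J\big((2-\eta,2]\big)$, and the claim follows.
\end{proof}

\end{document}
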